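\documentclass[12pt]{amsart}
\usepackage{fullpage,mathtools,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\begin{document}
\title{A converse theorem for $\GL(2m)$ with twists of prime conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We extend Weil's converse theorem to Euler products on $\GL(2m)$ over a
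number field. The twists have rank at most $m$, the bound conjectured by
Jacquet, and their conductors are $1$ or primes from a fixed set, which can
be chosen arbitrarily thin.
\end{abstract}
\maketitle

\section{Introduction}
Weil's converse theorem \cite{weil} asks for very few twists. Besides the
trivial character, it needs only the characters whose conductors lie in a
set of primes meeting every primitive arithmetic progression. Its
successors for $\GL(n)$, beginning with \cite{JL} and \cite{JPSS79}, use
twists by cuspidal representations of $\GL(r)$, and one can try to economize
on either the rank $r$ or the conductor. Cogdell and Piatetski-Shapiro
\cite{CPS96,CPS99} showed that $r\le n-2$ suffices for $n\ge3$, provided
that all conductors prime to a fixed finite set of places are allowed. One
can instead restrict to conductor $1$, by \cite[Theorem~3]{CPS94} and
\cite{BK}, but then $r$ has to run up to $n-1$. (Li and Zhang \cite{LZ}
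recently extended this to $n=2$ over fields with infinitely many units.) A
conjecture attributed to Jacquet (see \cite{CPS99,JLiu1}) predicts that
$r\le n/2$ suffices when all conductors are allowed. Its local analogue is a
theorem of Chai \cite{chai} and of Jacquet and Liu \cite{JLiu2}, but the
best global bound that we know of in the literature is still $n-2$.

Here we make both savings at once when $n$ is even, combining Jacquet's
range of ranks with Weil's set of conductors. Let $F$ be a number field with
ring of integers $\fo$ and ad\`ele ring $\A$. We say that a set $\cP$ of
prime ideals \emph{meets every ray class} if, for every nonzero ideal
$\fc\subseteq\fo$, each class in the ray class group modulo $\fc$ contains a
member of $\cP$. As usual, the complete $L$-function
$\Lambda(s,\pi\times\tau)$ is called \emph{nice} if it and
$\Lambda(s,\widetilde\pi\times\widetilde\tau)$ extend to entire functions,
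bounded in vertical strips, with
$$
\Lambda(s,\pi\times\tau)=\epsilon(s,\pi\times\tau)
\Lambda(1-s,\widetilde\pi\times\widetilde\tau).
$$

\begin{theorem}\label{thm1}
Let $n=2m\ge2$, and let $\pi=\bigotimes_v\pi_v$ be an irreducible admissible
representation of $\GL_n(\A)$ whose central character is trivial on
$F^\times$ and whose Euler product converges absolutely in some half-plane.
Let $\cP$ be a set of primes that meets every ray class. Suppose that
$\Lambda(s,\pi\times\tau)$ is nice for every unitary cuspidal automorphic
representation $\tau$ of $\GL_r(\A)$, $1\le r\le m$, whose conductor is
$\fo$ or a member of $\cP$.

Then there is an automorphic representation $\Pi$ of $\GL_n(\A)$ such that
$\Pi_v\cong\pi_v$ whenever $v$ is archimedean or $\pi_v$ is unramified.
\end{theorem}

At level one this gives a characterization of cusp forms.
\begin{theorem}\label{thm2}
In the setting of Theorem~\ref{thm1}, suppose also that $\pi$ is unramified
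at every finite place. Then $\pi$ is cuspidal automorphic.
\end{theorem}

Some comments on the scope of these results are in order.
\begin{enumerate}
\item There are only countably many ray classes, so $\cP$ can be chosen with
an arbitrarily slowly growing counting function. It can also be chosen to
avoid the primes at which $\pi$ ramifies.
\item For $n=2$ we recover Weil's theorem for Euler products. For $n=4$ the
range of ranks is that of \cite{CPS96}, and the gain is in the conductors.
For $n\ge6$ both are smaller than in \cite{CPS99}.
\item When $n=2$ and $F=\Q$, a finite set of primes depending on $\pi$ is
enough. We do not prove this for larger $n$, since the modulus of the ray
class that we use grows with the index of a Fourier coefficient. Dispensing
with $\cP$ altogether would include the problem of Conrey and Farmer
\cite{CF}.
\item We do not treat odd $n$.
\end{enumerate}

The proof rests on the Fourier coefficient along the unipotent radical of
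type $(2,\ldots,2)$, which generalizes the Shalika coefficient and also
appears in \cite{CFGK}. Its stabilizer is a copy of $\GL_2$. We relate this
coefficient to the twists of rank $m$ by exchanging roots
\cite[\S7.1]{GRS}, with the exchanges ordered by a deformation of weights as
in \cite{GGS}. Weil's argument can then be run inside the stabilizer, once
for each Whittaker coefficient on $\GL_m$. As in \cite[\S\S2--3]{booker},
the Euler product accounts for the imprimitive part of an additive twist, so
Weil's lemma on elliptic elements is not needed. Test vectors of the kind
constructed in \cite{BKL} then give us the twists of all conductors prime to
the bad places. Finally, following \cite{CPS99}, we remove degenerate
Fourier coefficients by a local condition and apply weak approximation.

\section{Lemmas}
Throughout, $\pi$ and $\cP$ are as in Theorem~\ref{thm1}. Put $G=\GL_n$, and
embed $H=\GL_m$ in $G$ by $h\mapsto\diag(h,I_m)$. Let $N$ and $N_H$ be their
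upper triangular unipotent subgroups. We write $e_i$ for the standard column
vectors and $E_{i,j}$ for the matrix units. For a column $a$ of length $m$
and a scalar $\beta$, set
$$
u(a)=I+\sum_{i=1}^ma_iE_{i,m+1}
\quad\text{and}\quad
u(\beta)=u(\beta e_1).
$$

Fix a nontrivial character $\psi$ of $F\backslash\A$ and a nonempty finite
set $S$ of finite places containing those at which $\pi$ or $\psi$ ramifies.
For a finite set $T$ of finite places, a subscript $T$ denotes the component
at $T$, and a superscript $T$ the component at all other places.

Let $\Xi_v$ be the standard module with unique irreducible quotient $\pi_v$;
at archimedean places we take its smooth vectors. Put
$\Xi=\bigotimes'_v\Xi_v$, and let $W_\xi$ be the Whittaker function of
$\xi\in\Xi$ with respect to the restriction to $N(\A)$ of
$$
\theta(g)=\psi(g_{1,2}+g_{2,3}+\cdots+g_{n-1,n}).
$$
For finite $v\notin S$, let $\xi_v^\circ$ be the spherical vector with
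$W_{\xi_v^\circ}(I)=1$. In a tensor product, $\xi^\circ$ stands for the
product of the $\xi_v^\circ$ over all finite places not otherwise specified.

We first recall the standard apparatus of converse theorems, for which see
\cite[\S6]{CPS94}, \cite{CPS99}, \cite[\S5]{cogdell} and the summary in
\cite[\S2]{JLiu1}. Let $P\subset G$ be the group of matrices with last row
$(0,\ldots,0,1)$, and let $Q$ be the stabilizer of $e_{m+1}$. Define
$$
U(\xi)=\sum_{\gamma\in N(F)\backslash P(F)}W_\xi(\gamma),\qquad
V(\xi)=\sum_{\gamma\in N(F)\backslash\alpha Q(F)\alpha^{-1}}
W_\xi(\gamma\alpha),\qquad
\alpha=\begin{psmallmatrix}&1&\\I_m&&\\&&I_{m-1}\end{psmallmatrix}.
$$
These series converge absolutely and are continuous in the archimedean
components of $\xi$. The functions $g\mapsto U(g\xi)$ and $g\mapsto V(g\xi)$
are smooth and of moderate growth. The form $U$ is invariant under $P(F)$,
and $V$ under $Q(F)$. Both are invariant under rational scalars, and hence
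under all rational diagonal matrices.

Call a linear form $\ell$ on $\Xi$ \emph{smooth} if all the functions
$g\mapsto\ell(g\xi)$ are smooth. If $C$ is a unipotent subgroup such that
$\theta$ is a character of $C(\A)$ and $\ell$ is invariant under $C(F)$, put
$$
\ell_C(\xi)=\int_{C(F)\backslash C(\A)}\ell(c\xi)\theta(c)^{-1}\,dc,
$$
with total volume $1$. For example, $U_N(\xi)=W_\xi(I)$. Let $Y\subseteq N$
be the unipotent radical of type $(m+1,1,\ldots,1)$, and let
$R'=YN_H=N\cap Q$. The function
$$
D_\xi(h)=(U-V)_Y(h\xi)\qquad\bigl(h\in H(F)\backslash H(\A)\bigr)
$$
measures the failure of the functional equations of rank $m$. Its Whittaker
function is $h\mapsto(U-V)_{R'}(h\xi)$.

Write $H(\A)=A_+\times H^1$, where $H^1$ is the kernel of $|\det|$ and
$A_+=\{z(y):y>0\}$ consists of positive real scalars at infinity, with
$|\det z(y)|=y$. Let $\Omega$ be the set of isobaric sums
$\tau=\tau_1\boxplus\cdots\boxplus\tau_k$ of unitary cuspidal
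representations that have total rank $m$ and are trivial on $A_+$. It
parametrizes the generic part of $L^2(H(F)\backslash H^1)$ \cite{MW}, and
carries a spectral measure $\mu$. After discarding a null set, we may regard
each $\tau\in\Omega$ as a space of cusp forms or Eisenstein series on which
the Whittaker coefficient is nonzero. For an automorphic form $f$ on
$A_+\backslash H(\A)$, put
$$
J_U(y;\xi,f)=\int_{H(F)\backslash H^1}U_Y(z(y)h\xi)f(h)\,dh,
$$
and define $J_V$ likewise. We call $(\xi,f)$ \emph{balanced} if
$J_U(y;\xi,f)=J_V(y;\xi,f)$ for all $y>0$. We use the following facts from
the sources above and the local theory of \cite{JPSS83,jacquet}.
\begin{itemize}
\item The Mellin transforms of $J_U$ and $J_V$ converge absolutely in a
right and a left half-plane, respectively, and unfold to integrals against
the $\theta^{-1}$-Whittaker function $W_f$ of $f$. In particular,
$J_U=J_V=0$ if $W_f=0$. The convergence uses only the polynomial growth of
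$f$, so applying it to derivatives of $\xi$ shows that $D_\xi$ and its
derivatives decay rapidly on $H(F)\backslash H^1$.
\item If $\xi$ and $f\in\tau\in\Omega$ are pure tensors, then in the
respective half-planes
\begin{equation}\label{eq:mellin}
\begin{aligned}
\int_0^\infty J_U(y;\xi,f)y^{s-\frac m2}\frac{dy}y
&=\prod_vZ_v(s,\xi_v,f_v),\\
\int_0^\infty J_V(y;\xi,f)y^{s-\frac m2}\frac{dy}y
&=\prod_v\gamma(s,\pi_v\times\tau_v,\psi_v)Z_v(s,\xi_v,f_v),
\end{aligned}
\end{equation}
where $Z_v$ is the meromorphic continuation of
$$
\int_{N_H(F_v)\backslash H(F_v)}
W_{\xi_v}(h)W_{f_v}(h)|\det h|^{s-\frac m2}\,dh.
$$
\item At a finite place with residue field of order $q_v$, the ratio
$Z_v(s,\xi_v,f_v)/L(s,\pi_v\times\tau_v)$ lies in $\C[q_v^{\pm s}]$. It
equals $1$ for normalized spherical data when $v\notin S$.
\end{itemize}

\begin{lemma}\label{lem:mellin}
Let $\tau=\tau_1\boxplus\cdots\boxplus\tau_k\in\Omega$.
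\begin{enumerate}
\item If the conductor of $\tau$ is $\fo$ or a member of $\cP$, then
$(\xi,f)$ is balanced for all $\xi\in\Xi$ and $f\in\tau$.
\item Let $(\xi,f)$ be a balanced pair of pure tensors, with $f\in\tau$,
such that $Z_v(s,\xi_v,f_v)$ is a nonzero constant multiple of
$L(s,\pi_v\times\tau_v)$ for every finite $v\notin S$. Then every pair of
pure tensors $(\xi',f')$ that agrees with $(\xi,f)$ at $S$ and at infinity
is balanced.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the conductor of $\tau$ is the product of those of the $\tau_i$, so
each $\Lambda(s,\pi\times\tau_i)$ is nice, and hence so is their product
$\Lambda(s,\pi\times\tau)$. By the usual argument \cite[\S5]{cogdell}, the
two lines of \eqref{eq:mellin} then continue to the same entire function,
bounded in vertical strips, and Mellin inversion gives $J_U=J_V$.

In (2), passing from $(\xi,f)$ to $(\xi',f')$ multiplies both lines of
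\eqref{eq:mellin} by the same finite sum $\sum_jc_j\rho_j^{s-m/2}$, with
$\rho_j>0$. Hence $J_U(y;\xi',f')=\sum_jc_jJ_U(y/\rho_j;\xi,f)$, and the
same formula holds for $J_V$.
\end{proof}

For a nonzero ideal $\fq\subseteq\fo$, let
$$
K(\fq)=\{h\in H(\widehat\fo):he_1\equiv e_1\bmod\fq\}.
$$
If $w$ is the long Weyl element of $H$, then $h\mapsto w\,{}^th^{-1}w$
carries this group to the one used in the theory of newvectors
\cite{JPSS81,matringe}. Thus $\tau\in\Omega$ has a nonzero $K(\fq)$-fixed
vector if and only if its conductor divides $\fq$. If the conductor equals
$\fq$, then the fixed space at each finite place $v$ is a line, and for
$v\notin S$ its nonzero Whittaker functions do not vanish at the identity.

\begin{lemma}\label{lem:spectral}
Let $\xi\in\Xi$.
\begin{enumerate}
\item If $(\xi,f)$ is balanced for almost all $\tau\in\Omega$ and all
$f\in\tau$, then $D_\xi=0$.
\item Let $\fq$ be prime to $S$. Suppose that $K(\fq)$ fixes $\xi$, and that
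$(U-V)_{R'}(h\xi)=0$ for every $h\in H(\A)$ whose components at the primes
dividing $\fq$ are trivial. Then $(\xi,f)$ is balanced for almost all
$\tau\in\Omega$ of conductor $\fq$ and all $f\in\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $y>0$, and let $\Phi$ be the $A_+$-invariant function that equals
$D_\xi(z(y)h)$ for $h\in H^1$. It is orthogonal to the non-generic spectrum,
so its spectral expansion reads
$$
\Phi(h)=\int_\Omega\Phi_\tau(h)\,d\mu(\tau).
$$
Here $\Phi_\tau$ is the smooth vector of $\tau$ representing
$f\mapsto\int\Phi\bar f$, and $\int_\Omega|\Phi_\tau(h)|\,d\mu(\tau)$ is
locally bounded in $h$ (see \cite[\S4]{arthur}). Complex conjugation
preserves $\mu$ and conductors, and (1) follows.

For (2), let $\varphi$ belong to the spherical Hecke algebra of $H$ at the
finite places outside $S$ and prime to $\fq$, and let
$\widehat\varphi(\tau)$ be its eigenvalue on $\tau$. Write
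$\mathcal W_\tau$ for the $\theta$-Whittaker function of $\Phi_\tau$.
Applying $\varphi$ to $\Phi$ and using the hypothesis, we obtain
$$
\int_\Omega\widehat\varphi(\tau)\mathcal W_\tau(h)\,d\mu(\tau)=0
\qquad\text{for }h\in H(F_\infty\times F_S).
$$
Only $\tau$ of conductor dividing $\fq$ contribute. By strong multiplicity
one \cite{JS}, their Satake parameters at these places define an injective
Borel map to a product of unitary spherical duals, which is compact and
metrizable. By the Stone--Weierstrass theorem, the $\widehat\varphi$ are
dense in the continuous functions on that product. So the finite measure
$\mathcal W_\tau(h)\,d\mu(\tau)$ has zero image there, and is therefore
zero.

Letting $h$ run through a countable dense set, we see that $\mathcal W_\tau$
vanishes on $H(F_\infty\times F_S)$ for almost all $\tau$. If $\tau$ has
conductor $\fq$, then the facts about newvectors recalled above force
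$\Phi_\tau=0$. To finish, let $y$ run through the positive rationals and use
the continuity of $J_U$ and $J_V$.
\end{proof}

The next lemma is a variant of the construction in \cite{BKL}.
\begin{lemma}\label{lem:test}
Let $v\notin S$ be finite, with uniformizer $\varpi$. Let $\tau_v$ be an
irreducible generic representation of $H(F_v)$ of conductor $(\varpi^c)$,
$c\ge1$, and let $f_v$ be its usual newvector. Put
$$
\xi_v^\sharp=\sum_{a\in(\varpi^{-c}\fo_v/\fo_v)^m}
\psi_v(-a_m)u(a)\xi_v^\circ.
$$
Then $Z_v(s,\xi_v^\sharp,f_v)$ is a nonzero constant multiple of
$L(s,\pi_v\times\tau_v)$.
\end{lemma}
\begin{proof}
For $h\in H(F_v)$ we have
$W_{u(a)\xi_v^\circ}(h)=\psi_v((ha)_m)W_{\xi_v^\circ}(h)$. Taking $a$
integral shows that $W_{\xi_v^\circ}(h)=0$ unless the last row of $h$ is
integral. Summing over $a$, we find that $W_{\xi_v^\sharp}(h)$ equals
$q_v^{cm}W_{\xi_v^\circ}(h)$ if that row is congruent to $(0,\ldots,0,1)$
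modulo $\varpi^c$, and vanishes otherwise. The set of such $h$ is the
product of the mirabolic subgroup of $H(F_v)$ and the compact group defining
the newvector. Hence, up to a nonzero constant, $Z_v(s,\xi_v^\sharp,f_v)$ is
$$
\int W_{\xi_v^\circ}\bigl(\diag(g,I_{m+1})\bigr)
W_{f_v}\bigl(\diag(g,1)\bigr)|\det g|^{s-\frac m2-1}\,dg,
$$
taken over $\GL_{m-1}(F_v)$ modulo its upper unipotent subgroup.

Let $\alpha_1,\ldots,\alpha_n$ be the Satake parameters of $\pi_v$, and
write $L(s,\tau_v)=\prod_{j=1}^{m-1}(1-\beta_jq_v^{-s})^{-1}$, allowing
$\beta_j=0$. Normalize $W_{f_v}(I)=1$. By \cite{shintani} and
\cite{matringe,miyauchi}, the two Whittaker functions vanish at
$g=\diag(\varpi^{\lambda_1},\ldots,\varpi^{\lambda_{m-1}})$ unless $\lambda$
is a partition, in which case their values are
$$
\delta(g)^{\frac12}|\det g|^{\frac{m+1}2}s_\lambda(\alpha_1,\ldots,\alpha_n)
\quad\text{and}\quad
\delta(g)^{\frac12}|\det g|^{\frac12}s_\lambda(\beta_1,\ldots,\beta_{m-1}).
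$$
Here $s_\lambda$ is the Schur polynomial and $\delta$ is the modulus
character of the Borel subgroup of $\GL_{m-1}$. By Cauchy's identity, the
integral equals
$\prod_{i,j}(1-\alpha_i\beta_jq_v^{-s})^{-1}$. This is
$L(s,\pi_v\times\tau_v)$, since $\pi_v$ is unramified.
\end{proof}

We now introduce the Fourier coefficient described in the introduction. For
real $k\ge0$, give the indices the weights
$$
w_k(i)=i\quad\text{and}\quad w_k(m+i)=i+k\qquad(1\le i\le m).
$$
Let $R_k$ be the group of matrices $I+\sum c_{i,j}E_{i,j}$, where the sum is
over the pairs with $w_k(j)-w_k(i)\ge1$ and $j\ne m+1$. The entries of $R_k$
that occur in $\theta$ have weight difference exactly $1$, so $\theta$ is a
character of $R_k(\A)$. Each $R_k$ lies in $P$ and fixes $e_1$ and
$e_{m+1}$, and we have $R_{m-1}=R'$.

Put $R=R_0$. This is the unipotent radical of type $(2,\ldots,2)$ whose
blocks are the pairs $\{i,m+i\}$. On $R(\A)$, the character $\theta$ is
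$\psi$ of the sum of the traces of the superdiagonal $2\times2$ blocks.
Therefore the image of $\GL_2$ under
$$
\Delta\begin{pmatrix}a&b\\c&d\end{pmatrix}
=\begin{pmatrix}aI_m&bI_m\\cI_m&dI_m\end{pmatrix}
$$
normalizes $R$ and preserves $\theta$.

\begin{lemma}\label{lem:exchange}
Let $T\supseteq S$ be a finite set of finite places, and let $\eta\in\Xi_T$.
There is a vector $\eta^*\in\Xi_T$ such that the following hold for every
smooth linear form $\ell$ that is invariant under the elements of $P(F)$
fixing $e_1$ and $e_{m+1}$.
\begin{enumerate}
\item If $\ell_{R'}$ vanishes on $\eta\otimes\Xi^T$, then $\ell_R$ vanishes
on $\eta^*\otimes\Xi^T$.
\item Let $t\in\GL_2(\A_f^T)$ be diagonal. Then $\ell_{R'}$ vanishes on
$\Xi_\infty\otimes\eta\otimes\Delta(t)\xi^\circ$ if and only if $\ell_R$
vanishes on $\Xi_\infty\otimes\eta^*\otimes\Delta(t)\xi^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
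It suffices to prove the lemma with $R_k$ and $R_{k+1}$ in place of $R$ and
$R'$, for each integer $k$ with $0\le k\le m-2$. Put $C=R_{k+1/2}$ and
$l=m-k-1$. Then $R_k=CX$ and $R_{k+1}=CX'$, where
$$
X=\Bigl\{I+\sum_{j=1}^lx_jE_{m+j,\,j+k+1}\Bigr\}
\quad\text{and}\quad
X'=\Bigl\{I+\sum_{j=1}^lx_j'E_{j+k+1,\,m+j+1}\Bigr\}.
$$
These are vector groups whose entries have weight difference $\frac12$ for
$w_{k+1/2}$. They therefore normalize $C$ and preserve $\theta$ on it, and
their commutators lie in $C$. Reading off the entries of weight difference
$1$, we get
$$
\theta(xx'x^{-1}x'^{-1})=\psi(\langle x,x'\rangle),\qquad
\langle x,x'\rangle=\sum_{j=1}^l(x_j-x_{j+1})x_j',
$$
where $x_{l+1}=0$. This pairing is unimodular over $\mathbb{Z}$, and it is
preserved by conjugation by $\Delta(t)$. For $x\in X(\A)$ and
$x'\in X'(\A)$ we thus have
\begin{equation}\label{eq:heis}
\ell_{CX'}(xx'\xi)=\psi(\langle x,x'\rangle)\ell_{CX'}(x\xi).
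\end{equation}

Consider the smooth function $x'\mapsto\ell_C(x'\xi)$ on
$X'(F)\backslash X'(\A)$. Since $\ell_C$ is invariant under $X(F)$, its
Fourier coefficient at $x\in X(F)$ is $\ell_{CX'}(x\xi)$. So
$\ell_C(\xi)=\sum_{x\in X(F)}\ell_{CX'}(x\xi)$, and the series converges
absolutely, and locally uniformly under translation of $\xi$. Integrating
over $X(F)\backslash X(\A)$ gives the absolutely convergent formula
$$
\ell_{CX}(\xi)=\int_{X(\A)}\ell_{CX'}(x\xi)\,dx.
$$

Choose a compact open subgroup $L\subset X(F_T)$ that fixes $\eta$, and let
$\eta^*$ be the average of $x'\eta$ over the annihilator of $L$ in
$X'(F_T)$. By \eqref{eq:heis}, the averaging confines $x_T$ to $L$, so that
$$
\ell_{CX}(\eta^*\otimes\xi')
=\vol(L)\int_{X(\A^T)}\ell_{CX'}(\eta\otimes x\xi')\,dx
\qquad\text{for }\xi'\in\Xi^T.
$$
This proves (1).

The vector $\Delta(t)\xi^\circ$ is fixed by the $\Delta(t)$-conjugates of
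$X(\widehat\fo^T)$ and $X'(\widehat\fo^T)$. These are each other's
annihilators, because $\psi$ is unramified outside $T$. Using
\eqref{eq:heis} again, we obtain a constant $\kappa>0$ such that
$$
\ell_{CX}\bigl(x'\xi_\infty\otimes\eta^*\otimes\Delta(t)\xi^\circ\bigr)
=\kappa\int_{X(F_\infty)}
\ell_{CX'}\bigl(x\xi_\infty\otimes\eta\otimes\Delta(t)\xi^\circ\bigr)
\psi(\langle x,x'\rangle)\,dx
$$
for all $\xi_\infty\in\Xi_\infty$ and $x'\in X'(F_\infty)$. Now (2) follows
from the injectivity of the Fourier transform.
\end{proof}

Our last lemma shows that a suitable vector at $S$ removes all degenerate
terms from the Fourier expansion along $R$.
\begin{lemma}\label{lem:expand}
Let $\eta\in\Xi_S$. There is a vector $\zeta\in\Xi_S$ with the following
property. If $\ell$ is a smooth linear form that is invariant under the
elements of $G(F)$ fixing $e_1$ and $e_{m+1}$, then $\ell$ vanishes on
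$\zeta\otimes\Xi^S$ if and only if $\ell_R$ vanishes on $\eta\otimes\Xi^S$.
\end{lemma}
\begin{proof}
For $1\le j\le m-1$, let $M_j\subset G$ be the general linear group on the
set of indices $\mathcal I_j=\{i,m+i:j<i\le m\}$. Let $A_j$ be the group of
matrices $I+Z$ with $Z$ supported in rows $j,m+j$ and columns
$\mathcal I_j$. Then $R=A_1\cdots A_{m-1}$, and the group fixing $e_1$ and
$e_{m+1}$ is $A_1M_1$. Put $\ell_0=\ell$ and $\ell_j=\ell_{A_1\cdots A_j}$.
For $j\ge2$, the group $A_jM_j$ is the subgroup of $M_{j-1}$ fixing $e_j$
and $e_{m+j}$, so it normalizes $A_1\cdots A_{j-1}$ and preserves $\theta$
on it. Hence $\ell_{j-1}$ is invariant under $A_j(F)M_j(F)$ for every $j$.

The characters of $A_j(F)\backslash A_j(\A)$ are
$I+Z\mapsto\psi(\tr ZB)$, where $B$ runs through the rational matrices with
two columns and with rows indexed by $\mathcal I_j$. The character $\theta$
corresponds to $B_0=(e_{j+1},e_{m+j+1})$. Let $\gamma_B$ be the identity
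matrix with columns $j+1$ and $m+j+1$ replaced by those of $B$. If
$\gamma_B$ is invertible, then it lies in $M_j(F)$ and takes $B_0$ to $B$.
In that case the Fourier coefficient of $a\mapsto\ell_{j-1}(a\xi)$ at $B$ is
$\ell_j(\gamma_B^{-1}\xi)$.

Starting from $\zeta_{m-1}=\eta$, we define $\zeta_{j-1}$ in terms of
$\zeta_j$ as follows. Choose a compact open additive group $L$ of matrices
over $F_S$, so small that $\gamma_B$ is invertible and fixes $\zeta_j$
whenever $B\in B_0+L$. Let $\zeta_{j-1}$ be the average of
$\theta(a)^{-1}a\zeta_j$ over the annihilator of $L$ in $A_j(F_S)$. The
averaging keeps the Fourier coefficients with $B\in B_0+L$ and removes the
others. Since $S$ is nonempty, the corresponding $\gamma_B$ lie in $M_j(F)$,
and
$$
\ell_{j-1}(\zeta_{j-1}\otimes\xi')
=\sum_{\substack{B\text{ rational}\\B\in B_0+L}}
\ell_j(\zeta_j\otimes\gamma_B^{-1}\xi')
\qquad\text{for }\xi'\in\Xi^S.
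$$
Take $\zeta=\zeta_0$. If $\ell_R$ vanishes on $\eta\otimes\Xi^S$, then
descending induction shows that $\ell$ vanishes on $\zeta\otimes\Xi^S$.

Conversely, suppose that $\ell$ vanishes on $\zeta\otimes\Xi^S$. Since
$R(F)$ is dense in $R(F_S)$, it vanishes on all $R(\A)$-translates of that
space, and so $\ell_R$ vanishes on $\zeta\otimes\Xi^S$. Finally,
$\ell_R(\zeta\otimes\xi')=\ell_R(\eta\otimes\xi')$, because every $A_j$ lies
in $R$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}
By the theory of the Kirillov model, the restrictions to $H(F_S)$ of the
Whittaker functions of $\Xi_S$ include all smooth $(N_H,\theta)$-equivariant
functions of compact support modulo $N_H(F_S)$. We may therefore fix a
vector $\xi_S\in\Xi_S$ that is invariant under $H(\fo_S)$ and whose
Whittaker function is not identically zero on $H(F_S)$. Our first goal is to
prove that
\begin{equation}\label{eq:goal}
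D_\xi=0\qquad\text{for all }\xi\in\xi_S\otimes\Xi^S.
\end{equation}

Let $\fq\subseteq\fo$ be an ideal prime to $S$, and let
$\beta\in\fq^{-1}\widehat\fo^S$. Since $hu(a)h^{-1}=u(ha)$, the group
$K(\fq)$ fixes $\xi_S\otimes u(\beta)\xi^\circ$. For such a vector, $J_U$
and $J_V$ vanish unless the conductor of $\tau$ divides $\fq$. Thus
Lemmas~\ref{lem:mellin}(1) and \ref{lem:spectral}(1) give
\begin{equation}\label{eq:known}
D_\xi=0\quad\text{for }
\xi\in\Xi_\infty\otimes\xi_S\otimes u(\beta)\xi^\circ,
\quad\text{if }\fq=\fo\text{ or }\fq\in\cP.
\end{equation}

Now let $\fq\ne\fo$ be any ideal prime to $S$. Let $q$ be a finite id\`ele
that generates $\fq$ and has component $1$ at the primes not dividing $\fq$.
We claim that
\begin{equation}\label{eq:claim}
(U-V)_{R'}(h\xi)=0\qquad\text{for }
\xi\in\Xi_\infty\otimes\xi_S\otimes u(q^{-1})\xi^\circ,
\end{equation}
whenever $h\in H(\A)$ is trivial at the primes dividing $\fq$. The component
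$h_\infty$ can be absorbed into $\xi$, and integral components act
trivially. So we may assume that $h\in H(F_T)$, where $T\supseteq S$ is a
finite set of primes not dividing $\fq$. Put
$\eta=h(\xi_S\otimes\xi^\circ)\in\Xi_T$, and let $\eta^*$ be given by
Lemma~\ref{lem:exchange}. Choose an ideal $\fn$ whose prime factors are the
members of $T$, such that the principal congruence subgroup of $G(\fo_T)$ of
level $\fn$ fixes both $\eta$ and $\eta^*$.

Call $g\in\SL_2(F)$ \emph{good} if $U_R=V_R$ on
$\Delta(g)(\Xi_\infty\otimes\eta^*\otimes\xi^\circ)$, and write
$\nu(\beta)=\begin{psmallmatrix}1&\beta\\&1\end{psmallmatrix}$. We need two
observations.
\begin{itemize}
\item[(a)] \emph{If $g$ has top row in $\fq^{-1}$, bottom row in $\fq$, and
is congruent to $I$ modulo $\fn$ at $T$, then $g$ is good.}

Indeed, with $t=\diag(q^{-1},q)$, the finite part of $g$ outside $T$ lies in
$t\SL_2(\widehat\fo^T)$, so the space in question is
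$\Xi_\infty\otimes\eta^*\otimes\Delta(t)\xi^\circ$. As $\Delta(t)$ is a
scalar times an element of $H(\A_f)$, \eqref{eq:known} with $\beta=0$ shows
that $(U-V)_{R'}$ vanishes on
$\Xi_\infty\otimes\eta\otimes\Delta(t)\xi^\circ$. Now apply
Lemma~\ref{lem:exchange}(2) to $U-V$.

\item[(b)] \emph{If $\beta\in F$ is divisible by $\fn$ at $T$, then
$\nu(\beta)$ is good if and only if $(U-V)_{R'}$ vanishes on
$\Xi_\infty\otimes\eta\otimes u(\beta)\xi^\circ$.}

To see this, put $\ell=(U-V)\circ u(\beta)$. Since $u(\beta)$ lies in $P(F)$
and preserves the span of $e_1$ and $e_{m+1}$, Lemma~\ref{lem:exchange}
applies to $\ell$. Since $u(\beta)$ normalizes $R'$ and preserves $\theta$,
we have $\ell_{R'}=(U-V)_{R'}\circ u(\beta)$. On the other hand,
$$
\Delta(\nu(\beta))u(\beta)^{-1}=I+\beta\sum_{i=2}^mE_{i,m+i}
\in P(F)\cap Q(F).
$$
Hence $\ell=(U-V)\circ\Delta(\nu(\beta))$, and so
$\ell_R=(U-V)_R\circ\Delta(\nu(\beta))$. As $u(\beta)$ fixes $\eta$, the
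assertion is Lemma~\ref{lem:exchange}(2) with $t=I$.
\end{itemize}

By the Chinese remainder theorem, choose $\beta\in\fn\fq^{-1}$ such that
$\beta-q^{-1}$ is integral at every finite place. The integral ideal
$\beta\fn\fq$ is prime to $\fq$, so there is a $c\in\fn\fq$ with
$d=1+c\beta\in\fq$. Then $\fc=c\fn\fq^{-1}$ is a nonzero integral ideal,
divisible by $\fn$ and prime to $\fq$. Choose $\fp\in\cP$ in the ray class
of $\fq$ modulo $\fc$. Then $\fp\notin T$ and $\fp=a\fq$ for some
$a\in1+\fc\fq^{-1}$. Put
$$
x=\frac{a-1}c\in\fn\fq^{-2},\qquad
b=\beta+xd\in\fn\fq^{-1},\qquad
\beta'=\frac ba\in\fn\fp^{-1},
$$
and consider the matrices
$$
g=\begin{pmatrix}1&\beta\\c&d\end{pmatrix}
=\begin{pmatrix}1&\\c&1\end{pmatrix}\nu(\beta),\qquad
g'=\nu(x)g=\begin{pmatrix}a&b\\c&d\end{pmatrix}
=\begin{pmatrix}a&\\c&a^{-1}\end{pmatrix}\nu(\beta').
$$
Both are good by (a), and $\nu(\beta')$ is good by (b) and \eqref{eq:known}.

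Let $\SL_2(F)$ act through $\Delta$. Then $U_R$ is invariant under upper
triangular matrices and $V_R$ under lower triangular ones. For
$\xi\in\Xi_\infty\otimes\eta^*\otimes\xi^\circ$ we therefore have
$$
\begin{aligned}
V_R(\nu(\beta)\xi)&=V_R(g\xi)=U_R(g\xi)=U_R(g'\xi)=V_R(g'\xi)\\
&=V_R(\nu(\beta')\xi)=U_R(\nu(\beta')\xi)=U_R(\nu(\beta)\xi).
\end{aligned}
$$
So $\nu(\beta)$ is good, and (b) gives \eqref{eq:claim}.

Next fix a pure tensor $\xi_\infty\in\Xi_\infty$. By \eqref{eq:claim} and
Lemma~\ref{lem:spectral}(2), for almost all $\tau\in\Omega$ of conductor
$\fq$ the pair
$$
\bigl(\xi_\infty\otimes\xi_S\otimes u(\mathbf a)\xi^\circ,\ f\bigr)
$$
is balanced for every $f\in\tau$ when $\mathbf a=q^{-1}e_1$. For such a
$\tau$, the same holds for every column
$\mathbf a\in(\fq^{-1}\widehat\fo^S)^m$. Indeed, if $\mathbf a$ has
denominator exactly $\fq$, then modulo integral columns it is an
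$H(\widehat\fo^S)$-translate of $q^{-1}e_1$, and the translation can be
moved onto $f$. Otherwise the vector is fixed by a conjugate of $K(\fq')$
for a proper divisor $\fq'$ of $\fq$, and $J_U=J_V=0$.

Taking a linear combination, we obtain a balanced pair with the components
$(\xi_v^\sharp,f_v)$ of Lemma~\ref{lem:test} at each $v\mid\fq$, spherical
components at the other finite places outside $S$, and arbitrary components
of $f$ at $S$ and at infinity. Lemma~\ref{lem:mellin}(2) now shows that
$(\xi_\infty\otimes\xi_S\otimes\xi',f)$ is balanced for all
$\xi'\in\Xi_f^S$ and all $f\in\tau$. This also holds when $\tau$ has
conductor $\fo$, by Lemma~\ref{lem:mellin}(1). It holds trivially when
$\tau$ ramifies in $S$, since $H(\fo_S)$ fixes $\xi_S$. There are countably
many $\fq$, so Lemma~\ref{lem:spectral}(1) yields \eqref{eq:goal}.

We now construct an automorphic form. Choose $h\in H(F_S)$ with
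$W_{\xi_S}(h)\ne0$, and from here on let $\eta=h\xi_S$, with $\eta^*$ given
by Lemma~\ref{lem:exchange} for $T=S$. By \eqref{eq:goal} and
Lemma~\ref{lem:exchange}(1),
\begin{equation}\label{eq:UV}
U_R=V_R\quad\text{on }\eta^*\otimes\Xi^S.
\end{equation}
These forms are not zero on that space. If they were, then $U_{R'}$ would
vanish on $\Xi_\infty\otimes\eta\otimes\xi^\circ$, by
Lemma~\ref{lem:exchange}(2). We can pass from $R'$ to $N$ by adjoining the
root groups at $(1,m+1),\ldots,(m,m+1)$ in turn, and each group in this
chain is normal in the next. Each step is an integral over $F\backslash\A$,
and by strong approximation it can be taken over elements whose finite part
fixes $\eta\otimes\xi^\circ$. So $U_N$ would vanish on
$\Xi_\infty\otimes\eta\otimes\xi^\circ$ too, which contradicts
$U_N(\xi)=W_\xi(I)$.

Let $\zeta$ be the vector that Lemma~\ref{lem:expand} attaches to $\eta^*$,
and put
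$$
\lambda(\xi')=V(\zeta\otimes\xi')\qquad(\xi'\in\Xi^S).
$$
By that lemma, $\lambda\ne0$. Let $\Gamma$ be the stabilizer of $\lambda$ in
$G(F)$, acting on $\Xi^S$. It contains all scalars and all elements of
$Q(F)$ that are sufficiently close to $I$ at $S$.

Suppose that $b\in F$ is so small at $S$ that $\Delta(\nu(b))$ fixes
$\eta^*$ and $u(b)$ fixes $\zeta$. Put $\ell=V-V\circ u(b)$. As in (b), we
have $\ell_R=V_R-V_R\circ\Delta(\nu(b))$. By \eqref{eq:UV}, this agrees on
$\eta^*\otimes\Xi^S$ with $U_R-U_R\circ\Delta(\nu(b))=0$. Hence $\ell$
vanishes on $\zeta\otimes\Xi^S$ by Lemma~\ref{lem:expand}, which means that
$u(b)\in\Gamma$. For $i\ne1,m+1$, the commutator of
$I+cE_{i,1}\in Q(F)$ and $u(b)$ is $I+cbE_{i,m+1}$. Fixing $c\in F^\times$
small at $S$, we see that $\Gamma$ contains
$I+\sum_{i\ne m+1}b_iE_{i,m+1}$ whenever the $b_i\in F$ are small enough at
$S$. Every element of $G(F)$ close to $I$ at $S$ is the product of a scalar,
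an element of $Q(F)$ and a matrix of this form, all three close to $I$ at
$S$. Therefore $\Gamma\supseteq G(F)\cap K_S$ for some compact open subgroup
$K_S\subset G(F_S)$.

By weak approximation, $G(\A)=G(F)K_SG(\A^S)$. For $\xi'\in\Xi^S$ we thus
get a well-defined smooth function on $G(F)\backslash G(\A)$ by setting
$$
\Phi_{\xi'}(\gamma kg)=\lambda(g\xi')
\qquad\bigl(\gamma\in G(F),\ k\in K_S,\ g\in G(\A^S)\bigr).
$$
For any compact open $K_f\subset G(\A_f)$, the set
$G(F)\backslash G(\A)/G(F_\infty)K_f$ is finite and has representatives in
$G(\A^S)$, so $\Phi_{\xi'}$ inherits moderate growth from $V$. Now restrict
to $K_\infty$-finite vectors, on which $\lambda$ is still nonzero, by
continuity. Then $\xi'\mapsto\Phi_{\xi'}$ is a nonzero equivariant map into
the space of automorphic forms.

Choose a pure tensor $\xi'$ whose components have nonzero image in the
$\pi_v$. It generates $\Xi^S$, so $\Phi_{\xi'}\ne0$. Let $\Pi$ be an
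irreducible quotient of the automorphic module generated by $\Phi_{\xi'}$.
For each $v\notin S$, the component $\Pi_v$ is an irreducible quotient of
$\Xi_v$, so $\Pi_v\cong\pi_v$.

We must still deal with the places of $S$ at which $\pi$ is unramified. By
\cite{langlands}, $\Pi$ is a constituent of $\Ind\sigma$ for some cuspidal
representation $\sigma$ of a Levi subgroup. Moreover, the constituents of
$\Ind\sigma$ are exactly the tensor products of local constituents that are
spherical almost everywhere, and all of them are automorphic. Let $v\in S$
be a place where $\pi_v$ is unramified. Repeating the proof with choices of
$\psi$ and $S$ that exclude $v$, we obtain an automorphic representation
that has component $\pi_v$ at $v$ and agrees with $\Pi$ almost everywhere.
By \cite{JS}, its cuspidal datum is associate to $\sigma$, so $\pi_v$ is a
constituent of $\Ind\sigma_v$. We may therefore replace $\Pi_v$ by $\pi_v$
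at each such place, and the result is again automorphic. This proves
Theorem~\ref{thm1}.

\section{Proof of Theorem~\ref{thm2}}
By Theorem~\ref{thm1}, $\pi$ is automorphic. It is therefore a constituent
of the representation induced from
$\sigma_1|\det|^{t_1}\otimes\cdots\otimes\sigma_k|\det|^{t_k}$, where the
$\sigma_i$ are unitary cuspidal and $t_1\le\cdots\le t_k$ are real. The
$\sigma_i$ have conductor $\fo$, since $\pi$ is unramified at all finite
places.

Suppose that $k\ge2$, so that $\sigma_1$ or $\sigma_k$ has rank at most $m$.
The hypotheses are symmetric in $\pi$ and $\widetilde\pi$, so we may assume
that $\sigma_1$ does. The finite part of
$\Lambda(s,\pi\times\widetilde\sigma_1)$ is
$\prod_iL_f(s+t_i,\sigma_i\times\widetilde\sigma_1)$. At $s=1-t_1$ the first
factor has a pole, and none of the others vanishes \cite{JS,shahidi}. The
archimedean factors have no zeros, so
$\Lambda(s,\pi\times\widetilde\sigma_1)$ has a pole, contrary to hypothesis.
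Hence $k=1$, and $\pi$ is cuspidal.

\end{document}
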